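\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
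\newcommand{\Z}{\mathbb Z}
\title{\textbf{Eigenvalues and Algebraic Hulls}\\[3pt]
\large Local tori, Tits indices, and rigidity without arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A Zariski-dense subgroup of an absolutely simple group singles out a form of that group over its trace field, called its algebraic hull. We prove that, for finitely generated subgroups with algebraic traces, the hull can be read from the eigenvalues. Weakly commensurable subgroups of groups of the same type have hulls with the same Tits indices. The hulls are isomorphic outside the types $A_n$ $(n\ge2)$, $D_{2n+1}$ and $E_6$, and also whenever one of them is the group of a quadratic or Hermitian form. Prasad and Rapinchuk established such conclusions for $S$-arithmetic groups; here they hold for thin groups and nonarithmetic lattices as well. The proof rests on an approximation theorem that prescribes the maximal torus of one element at finitely many places, where the subgroup may be unbounded and the completion need not be locally compact. Over every finitely generated field of characteristic zero, it shows that the Tits indices agree at all places whose residue field is algebraic over a finite field. Over the rational function field of a number field, the eigenvalues determine odd-dimensional quadratic and Hermitian forms up to similarity.
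\end{abstract}

\section{Introduction and main results}
\label{sec:intro}

Two questions can be put to the eigenvalues of a linear group that preserves a form. The first is whether the field they generate is large enough to bring the form to a standard shape. The second is whether they determine the form. Cano, Gusevskii and L\'opez-Flores~\cite{CGL}, continuing~\cite{CCG}, answered the first question for Zariski-dense subgroups of $\SU(m-1,1)$, $m\ge4$. The answer is positive over algebraic fields and can be negative over transcendental ones. This article concerns the second question, for simple groups of all types.

The main conclusion is that the rigidity of the ambient form, known for $S$-arithmetic groups, holds for all finitely generated Zariski-dense groups with algebraic traces (Theorem~\ref{thm:number}). It is deduced from Theorem~\ref{thm:approx}, which produces elements with prescribed local tori in an arbitrary Zariski-dense subgroup. Theorems~\ref{thm:indices} and~\ref{thm:rational} are the consequences for transcendental traces.

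\subsection{The main result: rigidity over number fields}

All base fields have characteristic zero, and a \emph{simple} group is connected, absolutely simple and adjoint. The \emph{trace field} of a Zariski-dense subgroup $\Gamma$ of a simple group is
\[
K=\Q(\tr\Ad\gamma:\gamma\in\Gamma).
\]
By Vinberg's theorem~\cite{Vinberg}, the ambient group has a $K$-form $G$, unique up to isomorphism, with $\Gamma\subset G(K)$. This is the \emph{algebraic hull} of $\Gamma$.

Two semisimple elements are \emph{weakly commensurable} if the multiplicative groups generated by their adjoint eigenvalues have a common element other than $1$. Two subgroups are weakly commensurable if every semisimple element of infinite order in either one is weakly commensurable to such an element of the other. Finitely generated, Zariski-dense, weakly commensurable subgroups have the same trace field \cite[Theorem~2]{PR09}. The problem is to compare their hulls $G_1$ and $G_2$.

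\paragraph{Rigidity of the hull.}
Suppose that the trace field is a number field and that $G_1$ and $G_2$ have the same type. Theorem~\ref{thm:number} shows that they are inner forms of each other, with the same Tits index over $K$ and over every completion. Moreover,
\[
G_1\simeq G_2\quad\text{over }K
\]
unless the type is $A_n$ $(n\ge2)$, $D_{2n+1}$ or $E_6$. These exceptions already occur for arithmetic groups \cite[\S9]{PR09}. They disappear if $G_1$ is the projective group of a quadratic form, or of a Hermitian form over a quadratic extension. In particular, the eigenvalues of a finitely generated Zariski-dense subgroup of $\SU(H)(K)$ with trace field $K$ determine $H$ up to similarity. The theorem also treats the only possible pair of different types, $B_n$ and $C_n$.

\paragraph{Thin groups and manifolds.}
When the hulls are isomorphic, the two groups have finite-index subgroups in one $S$-arithmetic group, with the same minimal set $S$ (Corollary~\ref{cor:envelope}). Call two Riemannian manifolds \emph{length-commensurable} if the rational multiples of the lengths of their closed geodesics form the same set. Corollary~\ref{cor:manifolds} shows that length-commensurable real hyperbolic manifolds of finite volume and dimension $n\ge4$, $n\not\equiv1\pmod4$, have isomorphic hulls, whether or not they are arithmetic. For noncompact manifolds the same holds in every real dimension $n\ge4$ and every complex dimension $n\ge2$.

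\subsection{The approximation theorem for tori}

A \emph{place} of a field is a class of nontrivial absolute values. We call it \emph{admissible} if it is archimedean or its residue field is algebraic over a finite field. Every place of a number field is admissible. A field of positive transcendence degree also has admissible places whose completions are not locally compact.

At an admissible place $v$, the contraction properties of $\Gamma$ define a Levi subgroup $M_v$ of a parabolic $K_v$-subgroup of $G$. Theorem~\ref{thm:approx} states that \emph{every} maximal $K_v$-torus of $M_v$ is, up to conjugacy, the torus of a regular element of $\Gamma$. It also states that finitely many places can be prescribed independently. Since $M_v$ contains a maximal split torus of $G$, the local Tits index is always visible on $\Gamma$. This remains true when $\Gamma$ is discrete in $G(K_v)$, so that ordinary weak approximation fails completely.

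\subsection{Transcendental trace fields}

For an arbitrary finitely generated trace field, Theorem~\ref{thm:indices} gives one bijection of Dynkin diagrams that matches the Tits indices of $G_1$ and $G_2$ at all admissible places. The places that are not locally compact carry additional information. For example, the octonion algebra $(-1,3,z)$ over $\Q(z)$ is a division algebra, although it splits over every locally compact completion. Using such places, Theorem~\ref{thm:rational} proves $G_1\simeq G_2$ over $k(z)$, with $k$ a number field, for the types $B_n$ and $G_2$ and for Hermitian forms of odd dimension.

We do not claim that the groups $\Gamma_i$ themselves are commensurable. Nor do we settle Rapinchuk's conjecture \cite[Conjecture~6.1]{Rap14} that, for every trace field, the groups weakly commensurable to a given one have only finitely many hulls.

\subsection{Earlier work and proof ideas}

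For $S$-arithmetic groups, the isomorphism of hulls and the equality of Tits indices are due to Prasad and Rapinchuk~\cite{PR09}. Type $D_{2n}$ was completed in \cite{PR10,Gar}, and the pair $B_n$, $C_n$ was treated by Garibaldi and Rapinchuk~\cite{GR}. For general Zariski-dense groups, \cite{PR09} recovers the trace field and, up to that pair, the type. Chernousov, Rapinchuk and Rapinchuk \cite[Theorem~1.8]{CRR} prove that all hulls in question have good reduction outside a fixed finite set of divisorial places. Over a number field this leaves finitely many possibilities, with no control at the excluded places. Our passage from generic elements to Dynkin diagrams, and from local to global isomorphisms, follows the strategy of~\cite{PR09}.

What has to be supplied is the existence of elements with prescribed tori. At real places one has the $\R$-regular elements of Benoist--Labourie~\cite{BL} and Prasad~\cite{Pr94}. At $p$-adic places where $\Gamma$ is bounded, one uses the openness of its closure \cite{PR03,Pink,PR17}. Neither method applies at a finite place where $\Gamma$ is unbounded, and such places occur for nonarithmetic lattices~\cite{Mila}.

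The contraction type that defines $M_v$ is Benoist's \cite[\S3]{Ben}, and simultaneous proximality goes back to Abels, Margulis and Soifer~\cite{AMS}. We study words $t^{n}h_b\cdots t^{n}h_1$ with $n$ running through the factorials. This device, and the closure of the semigroup of limiting blocks, come from \cite[\S4]{CGL}. There they are used for unitary groups over number fields, at places with at most one expanding eigenvalue. A real counterpart is the holonomy group of Guivarc'h and Raugi~\cite{GuR}.

We replace the exterior-power calculation of \cite{CGL} by a fixed point on the flag variety, which works for every parabolic subgroup. Maximality of the contraction type then forces the limiting Levi components to have unit eigenvalues. Their closure need not be open when $K_v$ is not locally compact. We show instead that its tangent directions are dense. The trace ring controls these directions, as in Pink's work~\cite{Pink}, through Razmyslov's identity for Capelli polynomials \cite[\S1.4]{Rowen}.

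\subsection{Organization}

Section~\ref{sec:return} defines $M_v$ and proves the return formula. Section~\ref{sec:approx} contains the approximation theorem. Section~\ref{sec:indices} matches the local Tits indices of weakly commensurable groups. Number fields and the geometric applications are treated in Section~\ref{sec:number}, and rational function fields in Section~\ref{sec:rational}.

\section{Contraction types and return to a Levi subgroup}
\label{sec:return}

In this section and the next, $K$ is a finitely generated field, $G$ is a simple $K$-group, and $\Gamma\subset G(K)$ is a Zariski-dense subgroup with trace field $K$. For each admissible place $v$ we fix an embedding $\overline K\subset\overline K_v$ and extend the absolute value to $\overline K_v$.

\subsection{The Levi subgroup at a place}

Let $\Delta$ be the set of vertices of the Dynkin diagram of $G$, with its usual Galois action. The \emph{type} of a real cocharacter $\lambda$ of a maximal torus is the set of simple roots that are positive on the dominant conjugate of $\lambda$. The roots that are nonnegative on $\lambda$ define a parabolic subgroup, to which we give the same type. Thus $G$ has type $\varnothing$ and Borel subgroups have type $\Delta$.

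Write $I_v(G)\subset\Delta$ for the type of a minimal parabolic $K_v$-subgroup. It is the set of distinguished vertices in the Tits index over $K_v$. The types of parabolic $K_v$-subgroups are exactly the subsets of $I_v(G)$ stable under $\Gal(\overline K_v/K_v)$. The Levi $K_v$-subgroups belonging to one type form a single $G(K_v)$-conjugacy class \cite{BT}.

For $g\in G(K_v)$, take a maximal torus containing the semisimple part $g_s$, and define a real cocharacter by
\[
\langle\chi,\nu_v(g)\rangle=\log|\chi(g_s)|_v.
\]
Let $\theta_v(g)$ be its type. Decompose the Lie algebra as
\begin{equation}\label{eq:decomp}
\mathfrak g=\mathfrak u^-\oplus\mathfrak m\oplus\mathfrak u,
\end{equation}
according as the eigenvalues of $\Ad g$ have absolute value less than, equal to, or greater than one. Galois automorphisms preserve absolute values, so this decomposition is defined over $K_v$. It gives opposite parabolic $K_v$-subgroups $MU$ and $MU^-$, the first of type $\theta_v(g)$, and $g\in M(K_v)$. Put
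\[
\theta_v(\Gamma)=\bigcup_{\gamma\in\Gamma}\theta_v(\gamma)\subset I_v(G).
\]
We let $M_v$ be a Levi $K_v$-subgroup of a parabolic $K_v$-subgroup of type $\theta_v(\Gamma)$. If $v$ is real, then $\theta_v(\Gamma)=I_v(G)$, because every Zariski-dense subgroup of a real semisimple group contains an $\R$-regular element \cite{BL,Pr94}.

The next two lemmas adapt \cite[Lemmas~4.7 and~4.5]{CGL}.

\begin{lemma}\label{lem:open}
Let $F/K$ be a field extension and $Y$ a proper closed subset of $G_F^b$. Then $Y\cap G(K)^b$ lies in a proper closed subset defined over $K$. Hence finitely many nonempty Zariski-open conditions, defined over possibly different extensions of $K$, hold simultaneously on a subset of $\Gamma^b$ that is Zariski-dense over every extension of $K$.
\end{lemma}
\begin{proof}
Write a nonzero function vanishing on $Y$ as $\sum a_if_i$, with $f_i\in K[G^b]$ and the $a_i\in F$ linearly independent over $K$. At a $K$-point of $Y$ all the $f_i$ vanish. The second assertion follows because $G^b$ is irreducible and $\Gamma^b$ is dense in it.
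\end{proof}

\begin{lemma}\label{lem:factorial}
Let $v$ be nonarchimedean and admissible, and let $F/K_v$ be finite. Suppose that all eigenvalues of $A\in\GL_d(F)$ have absolute value one. Then $A^{n!}\to1$, and $(A^{n!}-1)/n!$ converges to a matrix $\log A$, which is zero only if $A$ has finite order.
\end{lemma}
\begin{proof}
Let $p$ be the residue characteristic. The residue of an eigenvalue $u$ is a root of unity, so $u^e=1+x$ with $|x|<1$ for some $e\ge1$. The inequality $|(1+x)^p-1|\le|x|\max(|p|,|x|^{p-1})$ gives $u^{ep^k}\to1$. The $p^k$th powers of a unipotent matrix also tend to $1$. By the Jordan decomposition, some power $A^N$ is therefore $\exp Y$ with $Y$ small. For $n\ge N$ we have $A^{n!}=\exp(n!\,Y/N)$, and $n!\to0$ in $F$. The assertions follow, with $\log A=Y/N$.
\end{proof}

\subsection{One element of maximal type}

Fix a finite set $V$ of admissible places.

\begin{proposition}\label{prop:maximal}
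There is $t\in\Gamma$ with $\theta_v(t)=\theta_v(\Gamma)$ for every $v\in V$.
\end{proposition}
\begin{proof}
For $\alpha\in\Delta$, let $\rho_\alpha$ be an irreducible representation of $G_{\overline K}$ whose highest weight $\omega$ is a positive multiple of the fundamental weight of $\alpha$. Then $\omega-\alpha$ is a weight, and every weight other than $\omega$ is at most $\omega-\alpha$. Hence $\alpha\in\theta_v(g)$ if and only if $\rho_\alpha(g)$ is \emph{proximal} at $v$, meaning that it has a simple eigenvalue of strictly largest absolute value.

Choose $g_1,\ldots,g_b\in\Gamma$ with $\bigcup_i\theta_v(g_i)=\theta_v(\Gamma)$ for all $v\in V$. Consider a pair $(v,\alpha)$ with $v\in V$ and $\alpha\in\theta_v(\Gamma)$. Work over a finite extension of $K_v$ over which $\rho_\alpha$ and all the eigenvalues of the $\rho_\alpha(g_i)$ are defined. Suitable scalar multiples of $\rho_\alpha(g_i)^{n!}$ converge to a nonzero matrix $A_i$. For nonarchimedean $v$, divide $\rho_\alpha(g_i)$ by an eigenvalue of largest absolute value and apply Lemma~\ref{lem:factorial} on the dominant generalized eigenspaces. For archimedean $v$, normalize the norms and pass to a subsequence, which can be taken the same for all pairs and all $i$. At least one $\rho_\alpha(g_i)$ is proximal, and the corresponding $A_i$ has rank one.

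Since the $A_i$ are nonzero and $\rho_\alpha(G)$ spans the matrix algebra, the function
\[
(h_1,\ldots,h_b)\longmapsto\tr\bigl(A_1\rho_\alpha(h_1)\cdots A_b\rho_\alpha(h_b)\bigr)
\]
is not identically zero. By Lemma~\ref{lem:open}, one tuple in $\Gamma^b$ makes it nonzero for all pairs $(v,\alpha)$. Put $t_n=g_1^{n!}h_1\cdots g_b^{n!}h_b$. Scalar multiples of $\rho_\alpha(t_n)$ converge to a matrix of rank one and nonzero trace, which is proximal. By continuity of roots, $\rho_\alpha(t_n)$ is proximal for all pairs once $n$ is large in the subsequence.
\end{proof}

\subsection{The return formula}

Fix such an element $t$. For $v\in V$, we take for $M_v$ the Levi subgroup given by \eqref{eq:decomp} for $g=t$, and we write $U_v$, $U_v^-$ for the two unipotent radicals. On the open cell $U_v^-M_vU_v$, define
\[
\Phi_v(u^-mu)=m.
\]
Let $\overline M_v=M_v/Z(M_v)$ be the adjoint group of $M_v$; a bar will denote images in it.

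\begin{proposition}\label{prop:return}
Let $v\in V$, let $h_1,\ldots,h_b\in\Gamma$ lie in the open cell, with $b\ge1$, and put $\gamma_n=t^nh_b\cdots t^nh_1$. For large $n$, the element $\gamma_n$ is $G(K_v)$-conjugate to an element $m_n\in M_v(K_v)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The decomposition \eqref{eq:decomp} is the same for $m_n$ as for $t$. In particular, $\theta_v(\gamma_n)=\theta_v(\Gamma)$.
\item If $v$ is nonarchimedean, then $\overline m_{n!}$ converges to $\overline\Phi_v(h_b)\cdots\overline\Phi_v(h_1)$. All adjoint eigenvalues of this product have absolute value one.
\end{enumerate}
\end{proposition}
\begin{proof}
We omit the index $v$. Identify $U^-$ with $\mathfrak u^-$ by the exponential, so that conjugation by $t^n$ becomes a linear map whose norm tends to zero. For $x$ in a small closed ball $B$ about the identity of $U^-(K_v)$, write
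\[
h_ix=f_i(x)\,\mu_i(x)\,u_i(x)\in U^-MU.
\]
The three factors are analytic in $x$, and $\mu_i(1)=\Phi(h_i)$. After shrinking $B$, each $f_i$ is bounded and Lipschitz on $B$. For large $n$, the maps $x\mapsto t^nf_i(x)t^{-n}$ are therefore contractions of $B$, and their images shrink to the identity. Their composite has a fixed point, since $B$ is complete. We obtain points $x_1,\ldots,x_b,x_{b+1}=x_1$ of $B$, depending on $n$ and tending to $1$, such that
\[
t^nh_ix_i=x_{i+1}\cdot t^n\mu_i(x_i)\cdot u_i(x_i).
\]
Multiplying these identities gives
\begin{equation}\label{eq:return}
x_1^{-1}\gamma_nx_1\in m_nU(K_v),\qquad m_n=t^n\mu_b(x_b)\cdots t^n\mu_1(x_1).
\end{equation}

The elements $\mu_i(x_i)$ converge to $\Phi(h_i)$. Hence $\Ad m_n$ tends to zero on $\mathfrak u^-$, and $\Ad m_n^{-1}$ tends to zero on $\mathfrak u$. In particular, $\Ad m_n-1$ is invertible on $\mathfrak u$ for large $n$. Induction along the central series of $U$ shows that every element of $m_nU(K_v)$ is then $U(K_v)$-conjugate to $m_n$.

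Take a maximal torus of $M$ containing the semisimple part of $m_n$. The cocharacter $\nu=\nu_v(m_n)$ is positive on the roots of $\mathfrak u$. Choose positive roots of $M$ for which $\nu$ is dominant. Together with the roots of $\mathfrak u$, they form a positive system for $G$, and $\nu$ is dominant for it. The simple roots outside $M$ form the set $\theta_v(\Gamma)$, and $\nu$ is positive on them. Since $\theta_v(m_n)=\theta_v(\gamma_n)\subset\theta_v(\Gamma)$, it vanishes on all other simple roots. This proves (i).

For nonarchimedean $v$, Lemma~\ref{lem:factorial} gives $\overline t^{\,n!}\to1$, because $\overline M$ acts faithfully on its Lie algebra. The limit in (ii) now follows from \eqref{eq:return}. The assertion on eigenvalues follows from (i) by continuity of roots.
\end{proof}

\section{Simultaneous approximation of maximal tori}
\label{sec:approx}

For a regular semisimple $\gamma\in G(K)$, let $T_\gamma$ be the identity component of its centralizer.

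\begin{theorem}\label{thm:approx}
Let $K$ be a finitely generated field, $G$ a simple $K$-group, and $\Gamma\subset G(K)$ a Zariski-dense subgroup with trace field $K$. Let $V$ be a finite set of admissible places, and for each $v\in V$ let $T_v$ be a maximal $K_v$-torus of $M_v$. There is a regular semisimple element $\gamma\in\Gamma$ of infinite order such that, for every $v\in V$,
\[
\theta_v(\gamma)=\theta_v(\Gamma)\qquad\text{and}\qquad T_\gamma\text{ is $G(K_v)$-conjugate to }T_v.
\]
\end{theorem}

Conversely, the torus of a regular semisimple element of type $\theta_v(\Gamma)$ preserves its decomposition \eqref{eq:decomp}, and so is conjugate into $M_v$. The theorem therefore lists all the tori of elements of maximal type.

\medskip
\noindent\textit{Outline of the proof.}
By Proposition~\ref{prop:return}, it is enough to find a product of values of $\overline\Phi_v$ in a prescribed open set, for all nonarchimedean $v\in V$ at once. Lemma~\ref{lem:traces} shows that the traces of these products satisfy no relation between different places or different simple factors. Lemma~\ref{lem:directions} converts this into the density of tangent directions. Proposition~\ref{prop:target} then finds the product near the identity.

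\subsection{The semigroup of Levi components}

The field $K$ embeds in $\Q_p$ for infinitely many $p$ \cite[Proposition~2.1]{PR17}. We may therefore enlarge $V$ and assume that its set $V_f$ of nonarchimedean places is nonempty. Choose $t$ by Proposition~\ref{prop:maximal}. After conjugating $T_v$, we may take $M_v$ to be the Levi subgroup attached to $t$. By Lemma~\ref{lem:open}, there is a nonempty open $K$-subvariety $\Omega\subset G$ whose $K$-points lie in the open cells for all $v\in V$. Let
\[
\mathcal T\subset\prod_{v\in V_f}\overline M_v(K_v)
\]
be the semigroup generated by the elements $(\overline\Phi_v(h))_v$ with $h\in\Gamma\cap\Omega$, and let $C$ be its closure. By Proposition~\ref{prop:return}(ii) and Lemma~\ref{lem:factorial}, each $c\in\mathcal T$ satisfies $c^{n!}\to1$. Thus $c^{-1}=\lim c^{n!-1}$ lies in $C$, and $C$ is a group.

Each $\overline M_v$ is a product of groups $\Res_{F_j/K_v}L_j$, where $F_j/K_v$ is finite and $L_j$ is a simple $F_j$-group. Let $J$ be the set of all these indices $j$, for all $v\in V_f$, and write $v(j)$ for the place of $j$. Then
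\[
\prod_{v\in V_f}\overline M_v(K_v)=\prod_{j\in J}L_j(F_j).
\]
Put $\mathfrak l_j=\Lie L_j$ and $\mathcal F=\prod_jF_j$. The map $\overline\Phi_v$ is surjective as a map of varieties. Hence $\overline\Phi_v(\Gamma\cap\Omega)$ is Zariski-dense in $\overline M_v$ over every extension of $K_v$, and the image of $\mathcal T$ in each $L_j$ is Zariski-dense. Let $R\subset\mathcal F$ be the $\Q$-algebra generated by the tuples $(\tr_{F_j}\Ad c_j)_{j\in J}$ with $c\in\mathcal T$. If $J$ is empty, the next three statements are vacuous.

\subsection{Independence of the traces}

The hypothesis on the trace field is used only in the following lemma.

\begin{lemma}\label{lem:traces}
The fractions $r/s$, with $r,s\in R$ and $s$ invertible in $\mathcal F$, are dense in $\mathcal F$.
\end{lemma}
\begin{proof}
Let $B$ be the closure of the ring of these fractions. It contains $\Q$, and it contains the inverse of each of its elements that is invertible in $\mathcal F$.

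\emph{Reduction to a complete field.}
For $b\in B$, the sequence $b/(b+n!)$ converges to the idempotent $e\in\mathcal F$ with the same support as $b$. So $e\in B$, and $e(b+1-e)^{-1}$ is an inverse of $b$ in $eB$. It follows that $B$ is a product of fields, indexed by the blocks of a partition of $J$. Let $E$ be one of these fields, with block $J_0$. We must show that $J_0$ consists of one index $j$ and that $E=F_j$.

The embeddings $E\to F_j$, $j\in J_0$, induce nontrivial absolute values on $E$. Suppose that they were not all equivalent. Weak approximation for absolute values would give $x\in E$ with $|x|>1$ on one equivalence class and $|x|<1$ on the others. Then $x^n/(1+x^n)$ would converge to a nontrivial idempotent of the field $E$, which is impossible. So $E$ carries a single place, and it is complete because it is closed in $\prod_{J_0}F_j$.

\emph{The field $E$ contains $K$.}
Let $\mathbb U\supset E$ be an algebraically closed field of cardinality greater than that of every $F_j$. Take $j,j'\in J_0$ and $E$-embeddings $\sigma:F_j\to\mathbb U$ and $\sigma':F_{j'}\to\mathbb U$. Let $\tau_j(h)$ be the adjoint trace of the $j$th component of $\overline\Phi_{v(j)}(h)$. This is a nonconstant rational function on $G_{F_j}$. Since $R\subset B$, we have
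\begin{equation}\label{eq:traces}
\sigma(\tau_j(h))=\sigma'(\tau_{j'}(h))\qquad(h\in\Gamma\cap\Omega).
\end{equation}
Let $Y$ be the Zariski closure of $\{(\sigma h,\sigma'h):h\in\Gamma\}$ in $G^\sigma\times G^{\sigma'}$. It maps onto both simple factors. By Goursat's lemma, it is either the whole product or the graph of an isomorphism. In the first case, \eqref{eq:traces} would identify a nonconstant function of the first variable with a function of the second. So $Y$ is a graph. Isomorphisms preserve adjoint traces, and these generate $K$. Therefore
\[
\sigma|_K=\sigma'|_K.
\]
For $j=j'$, this says that every element of $K\subset F_j$ has the same image under all $E$-embeddings. In characteristic zero this forces $K\subset E$. For $j\ne j'$, it says that the two resulting embeddings $K\to E$ coincide.

\emph{Separation of the simple factors.}
All the places $v(j)$, $j\in J_0$, are now induced by the place of $E$, so they equal one place $v$. Since $E$ is complete, it contains $K_v$, compatibly with the inclusions $K_v\subset F_j$. Thus $\sigma$ and $\sigma'$ agree on $K_v$, and $(j,\sigma)$ and $(j',\sigma')$ label simple factors of $\overline M_v$ over $\mathbb U$. By \eqref{eq:traces}, their adjoint characters agree on a Zariski-dense set. Distinct factors have distinct adjoint characters, so $(j,\sigma)=(j',\sigma')$. Hence $J_0=\{j\}$, and $F_j$ has only one $E$-embedding in $\mathbb U$. This gives $E=F_j$.
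\end{proof}

\subsection{Density of directions}

\begin{lemma}\label{lem:directions}
Let $\mathfrak c\subset\prod_j\mathfrak l_j$ be a $\Q$-subspace that is stable under $\Ad\mathcal T$ and has nonzero projection to every $\mathfrak l_j$. For each $j$, let $\mathcal O_j\subset\mathfrak l_j$ be a nonempty open set stable under multiplication by $F_j^\times$. Then $\mathfrak c$ meets $\prod_j\mathcal O_j$.
\end{lemma}
\begin{proof}
Let $\mathcal A\subset\prod_j\End_{F_j}\mathfrak l_j$ be the $\Q$-span of $\Ad\mathcal T$. It is closed under products and preserves $\mathfrak c$. By Zariski density and Burnside's theorem, its $j$th projection spans $\End_{F_j}\mathfrak l_j$ over $F_j$.

Let $J_d=\{j:\dim_{F_j}\mathfrak l_j=d\}$. For $d$ with $J_d\ne\varnothing$, put $N=d^2$ and consider the Capelli polynomial
\[
\kappa(x;y)=\sum_{\pi\in S_N}\sgn(\pi)\,y_0x_{\pi(1)}y_1\cdots x_{\pi(N)}y_N.
\]
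It is alternating in the $N$ variables $x_i$, so it vanishes on matrices of size less than $d$. It is nonzero on matrices of size $d$: take for the $x_i$ all the matrix units, and for the $y_i$ matrix units that annihilate every term but one. Its values then span a nonzero ideal, hence the whole matrix algebra. Left multiplication by a $d\times d$ matrix $a$ has trace $d\tr(a)$ on the $N$-dimensional space of matrices. Since $\kappa$ is alternating, it follows that
\begin{equation}\label{eq:capelli}
\sum_{i=1}^N\kappa(x_1,\ldots,ax_i,\ldots,x_N;y)=d\,\tr(a)\,\kappa(x;y)
\end{equation}
for matrices of size $d$.

Let $\mathfrak c_d\subset\mathfrak c$ be spanned over $\Q$ by the vectors $\kappa(x;y)Y$, where all $x_i,y_i\in\mathcal A$ and $Y\in\mathfrak c$. Its components vanish on $J_{d'}$ for $d'<d$. By \eqref{eq:capelli}, its projection $\mathfrak n$ to $\prod_{J_d}\mathfrak l_j$ is an $R$-module. By multilinearity, $\mathfrak n$ spans each $\mathfrak l_j$, $j\in J_d$, over $F_j$. A point of $\prod_{J_d}\mathcal O_j$ can therefore be written as $\sum_if_iY_i$ with $f_i\in\mathcal F$ and $Y_i\in\mathfrak n$. Use Lemma~\ref{lem:traces} to approximate the $f_i$ by fractions $r_i/s$ with a common denominator. The sets $\mathcal O_j$ are open and stable under scalars, so $\sum_ir_iY_i\in\mathfrak n$ lies in $\prod_{J_d}\mathcal O_j$. Lift this vector to $Z_d\in\mathfrak c_d$.

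Finally, put $Z=\sum_d(n!)^{-d}Z_d\in\mathfrak c$. For $j\in J_d$, the terms with index greater than $d$ have zero $j$th component. Hence the $j$th component of $(n!)^dZ$ tends to that of $Z_d$ as $n\to\infty$. For large $n$, we obtain $Z\in\prod_j\mathcal O_j$.
\end{proof}

\subsection{Selection of one word}

The image of $T_v$ in $\overline M_v$ is a product of tori $\Res_{F_j/K_v}T_j$, with $T_j$ a maximal $F_j$-torus of $L_j$. Let $\mathcal O_j$ be the set of $L_j(F_j)$-conjugates of the regular elements of $\Lie T_j$. It is stable under $F_j^\times$. It is open by the implicit function theorem, since conjugation is a submersion at regular elements.

The exponential identifies small neighborhoods of $0\in\mathfrak l_j$ and $1\in L_j(F_j)$. Let $\mathcal U$ be the open set of all $\exp Y$ with $Y\in\prod_j\mathcal O_j$ sufficiently small. The $j$th component of an element of $\mathcal U$ is conjugate to an element of $T_j(F_j)$ at which the value of each root has infinite order. Indeed, these values are exponentials of small nonzero numbers.

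\begin{proposition}\label{prop:target}
The semigroup $\mathcal T$ meets $\mathcal U$.
\end{proposition}
\begin{proof}
Let $\mathfrak c_0$ be the set of $Y\in\prod_j\mathfrak l_j$ for which there is a sequence $c_n\in C$ with
\[
(\Ad c_n-1)/n!\longrightarrow\ad Y.
\]
Products, inverses and conjugates of such sequences show that $\mathfrak c_0$ is an additive group stable under $\Ad C$. By Lemma~\ref{lem:factorial}, it contains $\log c$ for every $c\in\mathcal T$.

The projection of $\mathfrak c_0$ to $\mathfrak l_j$ is nonzero. Otherwise, the image of $\mathcal T$ in $L_j(F_j)$ would consist of elements of finite order and would be a torsion group. By Schur's theorem it would be virtually abelian, contrary to its Zariski density.

Apply Lemma~\ref{lem:directions} to $\Q\mathfrak c_0$ and clear denominators. This gives $Y\in\mathfrak c_0\cap\prod_j\mathcal O_j$. For the corresponding sequence, $c_n\to1$ and $(\log c_n)/n!\to Y$. Hence $c_n\in\mathcal U$ for large $n$. The set $\mathcal U$ is open and $\mathcal T$ is dense in $C$, so the proposition follows.
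\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Choose $h_1,\ldots,h_b\in\Gamma\cap\Omega$, with $b\ge1$, such that $(\overline\Phi_v(h_b)\cdots\overline\Phi_v(h_1))_{v\in V_f}$ lies in $\mathcal U$. With this list fixed, take $n$ large and put
\[
\gamma=t^{n!}h_b\cdots t^{n!}h_1.
\]
By Proposition~\ref{prop:return}, for every $v\in V$ we have $\theta_v(\gamma)=\theta_v(\Gamma)$, and $\gamma$ is conjugate to an element $m_v\in M_v(K_v)$. Moreover, $(\overline m_v)_{v\in V_f}\in\mathcal U$.

Let $v\in V_f$. Since $G$ is adjoint, the character group of $Z(M_v)$ is free on the set $\theta_v(\Gamma)$, which the Galois group permutes. Hilbert's theorem~90 gives $H^1(K_v,Z(M_v))=1$, so $M_v(K_v)\to\overline M_v(K_v)$ is surjective. Therefore $m_v$ is $M_v(K_v)$-conjugate to an element of $T_v(K_v)$. At that element, the roots of $M_v$ take values of infinite order, by the choice of $\mathcal U$. The other roots take values of absolute value different from one, by Proposition~\ref{prop:return}(i). Thus $\gamma$ is regular semisimple of infinite order, and $T_\gamma$ is conjugate to $T_v$.

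At a complex place, all maximal tori are conjugate. At a real place, $T_\gamma$ is conjugate into $M_v$, and $\theta_v(\Gamma)=I_v(G)$. The derived group of $M_v$ is then compact, so all maximal $\R$-tori of $M_v$ are conjugate.
\end{proof}

\begin{corollary}\label{cor:generic}
Suppose in addition that $\Gamma$ is finitely generated, and let $K'/K$ be a finite Galois extension splitting $G$. Then $\gamma$ can be chosen so that the image of $\Gal(\overline K/K')$ in the automorphism group of the character lattice $X(T_\gamma)$ is the Weyl group.
\end{corollary}
\begin{proof}
The image lies in the Weyl group because $G$ splits over $K'$. The matrix entries of $\Ad\Gamma$ lie in a finitely generated ring. By \cite[Proposition~2.1]{PR17}, there are infinitely many places $v$ with $K_v=\Q_p\supset K'$ at which this ring is integral. At these places $\theta_v(\Gamma)=\varnothing$ and $M_v=G$. By \cite[Theorem~3.1]{PR09}, there are maximal tori at finitely many of them, outside $V$, such that every maximal $K$-torus locally conjugate to all of these has Galois image over $K'$ containing the Weyl group. Add these places and tori to the data of Theorem~\ref{thm:approx}.
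\end{proof}

\begin{remark}
Both restrictions in Theorem~\ref{thm:approx} are needed. In the Schottky groups of \cite[Theorem~2.1]{CGL}, every nontrivial element has type $\Delta$, and only one class of local tori occurs. So $M_v$ cannot be replaced by $G$. Next, suppose that $\Gamma\subset\PGL_2(\Q[z])$ reduces faithfully at $z=0$ to a purely hyperbolic group. At the $z$-adic place $\Gamma$ is bounded, but no regular element has a ramified torus. So some condition on the residue field is necessary.
\end{remark}

\section{Tits indices of weakly commensurable groups}
\label{sec:indices}

For the rest of the article, $\Gamma_1$ and $\Gamma_2$ are finitely generated, Zariski-dense, weakly commensurable subgroups of simple groups over a common field. We write $K$ for their common trace field, which is finitely generated, and $G_i$ for their hulls. Thus $\Gamma_i\subset G_i(K)$. Let $\Delta_i$ be the set of vertices of the Dynkin diagram of $G_i$.

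\begin{theorem}\label{thm:indices}
There is a $\Gal(\overline K/K)$-equivariant bijection $\phi:\Delta_1\to\Delta_2$, preserving the Coxeter diagrams, such that
\begin{equation}\label{eq:match}
\phi(I_v(G_1))=I_v(G_2),\qquad\phi(\theta_v(\Gamma_1))=\theta_v(\Gamma_2)
\end{equation}
for every admissible place $v$ of $K$.
\end{theorem}

Fix a finite Galois extension $K'/K$ splitting both hulls. Call a regular semisimple element of infinite order \emph{generic} if $\Gal(\overline K/K')$ acts on the characters of its torus through the full Weyl group. Both groups contain generic elements, by Corollary~\ref{cor:generic}. The following lemma is a version of the isogeny theorem of \cite[\S4]{PR09}; we include its proof.

\begin{lemma}\label{lem:isogeny}
Let $\gamma_1\in\Gamma_1$ be generic, with torus $T_1$. Let $\gamma_2\in\Gamma_2$ be a semisimple element weakly commensurable to it, and $T_2$ a maximal $K$-torus containing $\gamma_2$. Let
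\[
e_i:X(T_i)\otimes\Q\longrightarrow\overline K^\times\otimes\Q
\]
be evaluation at $\gamma_i$. There is a Galois-equivariant isomorphism $\iota:X(T_1)\otimes\Q\to X(T_2)\otimes\Q$ with $e_2\iota=e_1$. It carries the Weyl group $W_1$ onto the Weyl group $W_2$.
\end{lemma}
\begin{proof}
The maps $e_i$ are equivariant, and $X(T_1)\otimes\Q$ is an irreducible Galois module. Since $\gamma_1$ has infinite order, $e_1$ is nonzero, hence injective. In particular, the group generated by the eigenvalues of $\gamma_1$ is torsion-free. Weak commensurability therefore says that the images of $e_1$ and $e_2$ meet nontrivially. By irreducibility, the image of $e_1$ is contained in that of $e_2$, so $\dim T_1\le\dim T_2$. The same argument with a generic element of $\Gamma_2$ shows that the two ranks are equal. Hence $e_2$ is injective with the same image as $e_1$, and we put $\iota=e_2^{-1}e_1$.

The group $\Gal(\overline K/K')$ acts on $X(T_1)$ through $W_1$, and on $X(T_2)$ through a subgroup of $W_2$. Thus $\iota W_1\iota^{-1}\subset W_2$. By symmetry $|W_1|=|W_2|$, so this inclusion is an equality.
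\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indices}]
Let $V$ be a finite set of admissible places. For each $v\in V$, the Levi subgroup $M_v$ attached to $\Gamma_1$ contains a maximal $K_v$-split torus of $G_1$. Choose $T_v\subset M_v$ containing it. Corollary~\ref{cor:generic} gives a generic $\gamma_1\in\Gamma_1$ with these local tori and with $\theta_v(\gamma_1)=\theta_v(\Gamma_1)$ for $v\in V$. Take $\gamma_2$, $T_2$ and $\iota$ as in Lemma~\ref{lem:isogeny}.

The reflections in a Weyl group are exactly the reflections in its roots. So $\iota$ matches the Weyl chambers of the two tori and their walls. This gives a bijection $\phi_V:\Delta_1\to\Delta_2$ that preserves the Coxeter diagrams and matches the types of corresponding real cocharacters. A Galois automorphism acts on $\Delta_i$ through its unique composite with a Weyl element that preserves a given chamber. Hence $\phi_V$ is equivariant.

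Let $v\in V$. The torus $T_1$ has a $K_v$-cocharacter defining a minimal parabolic $K_v$-subgroup, of type $I_v(G_1)$. A positive multiple of the corresponding rational cocharacter of $T_2$ is a $K_v$-cocharacter. It defines a parabolic $K_v$-subgroup of $G_2$ of type $\phi_V(I_v(G_1))$. Therefore
\[
\phi_V(I_v(G_1))\subset I_v(G_2).
\]
The identity $e_2\iota=e_1$ shows that $\nu_v(\gamma_1)$ corresponds to $\nu_v(\gamma_2)$. Therefore
\[
\phi_V(\theta_v(\Gamma_1))=\theta_v(\gamma_2)\subset\theta_v(\Gamma_2).
\]
Exchanging the two groups gives the opposite inequalities between cardinalities. Both inclusions are thus equalities.

For each finite $V$, we have found an equivariant isomorphism of Coxeter diagrams satisfying \eqref{eq:match} on $V$. There are only finitely many bijections $\Delta_1\to\Delta_2$, so one of them works for all $V$.
\end{proof}

\section{Number fields and global rigidity}
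\label{sec:number}

\begin{theorem}\label{thm:number}
Let $\Gamma_1,\Gamma_2$ be finitely generated, Zariski-dense, weakly commensurable subgroups of simple groups. Suppose that their trace field $K$ is a number field, and let $G_1,G_2$ be their hulls.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If the hulls have different types, these are $B_n$ and $C_n$ with $n\ge3$. Both hulls then split at every finite place, and at each real place they are both split or both anisotropic.
\item If the hulls have the same type, they are inner forms of each other. Their Tits indices are isomorphic over $K$ and over every completion of $K$.
\item If the hulls have the same type, they are isomorphic over $K$ provided that
\begin{equation}\label{eq:kernel}
\begin{gathered}
\text{at every finite place, all components of the}\\
\text{semisimple anisotropic kernel of $G_1$ have type }A_1.
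\end{gathered}
\end{equation}
This condition holds if the type is not $A_n$ $(n\ge2)$, $D_{2n+1}$ or $E_6$. It also holds if $G_1$ is the projective group of a quadratic form over $K$, or of a Hermitian form over a quadratic extension of $K$.
\end{enumerate}
\end{theorem}

A trivial kernel satisfies the condition in \eqref{eq:kernel}. We first compare the hulls over local fields. This step does not require $K$ to be a number field.

\subsection{Comparison over locally compact completions}

\begin{proposition}\label{prop:local}
Let $K$ be any finitely generated trace field, and consider the places $v$ for which $K_v$ is locally compact.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If the hulls have different types, these are $B_n$ and $C_n$ with $n\ge3$. Over each such $K_v$ the hulls are both split or both anisotropic.
\item If they have the same type, they are the twists of one quasi-split simple group $G^*$ by classes $\xi_1,\xi_2\in H^1(K,G^*)$ that give the same distinguished vertices over each such $K_v$. The two classes have the same image in $H^1(K_v,G^*)$ if $v$ is archimedean, or if the condition in \eqref{eq:kernel} holds at $v$.
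\end{enumerate}
\end{proposition}
\begin{proof}
Take $\phi$ from Theorem~\ref{thm:indices}. Suppose first that it is not an isomorphism of Dynkin diagrams. Then it reverses the arrow of a multiple edge, and the pair of types is $\{B_n,C_n\}$ with $n\ge2$, or $\{F_4,F_4\}$, or $\{G_2,G_2\}$. By the tables of~\cite{Tits}, the sets of distinguished vertices over a local field, other than $\varnothing$ and $\Delta$, are
\[
B_n:\ \{1,\ldots,r\},\qquad C_n:\ \{2,4,\ldots,2r\},\qquad F_4:\ \text{the short end vertex}.
\]
There are none for $G_2$. The arrow-reversing bijection sends $i$ to $i$ for the pair $B_n,C_n$, and it exchanges the two ends of $F_4$. It never matches two of the listed sets. So at each $v$ both hulls are split or both are anisotropic. This proves (a). For $B_2=C_2$, $F_4$ and $G_2$, it shows that the arrow-preserving bijection also matches the indices.

In case (b) we thus have an equivariant isomorphism of Dynkin diagrams matching the local indices. It identifies the quasi-split inner forms of $G_1$ and $G_2$ with one group $G^*$, and gives the classes $\xi_i$.

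Fix $v$, and let $M^*$ be a Levi subgroup of the parabolic $K_v$-subgroup of $G^*$ of type $I_v(G_1)$. Both twisted groups have a parabolic $K_v$-subgroup of this type. Hence each $\xi_i$ comes, over $K_v$, from a class $\eta_i\in H^1(K_v,M^*)$. That parabolic subgroup is minimal, so the twist of the adjoint group $\overline M^*$ by $\eta_i$ is anisotropic. As in the proof of Theorem~\ref{thm:approx}, we have $H^1(K_v,Z(M^*))=1$. The fibers of
\[
H^1(K_v,M^*)\longrightarrow H^1(K_v,\overline M^*)
\]
are orbits of this group, so the map is injective. It remains to see that only one class in $H^1(K_v,\overline M^*)$ has an anisotropic twist.

There is nothing to prove for a complex place. For a real place, twist so that the base point is the compact form. Every class is then represented by a real element $x$ with $x^2=1$ \cite[III, \S4.5]{Serre}. Conjugation by $x$ is a Cartan involution of the corresponding twist. Since the center is trivial, this twist is compact only for $x=1$.

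For a nonarchimedean place, the hypothesis makes $\overline M^*$ a product of groups $\Res_{F/K_v}\PGL_2$. A class is a tuple of quaternion algebras over the local fields $F$. The twist is anisotropic exactly when each of them is the unique quaternion division algebra.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:number}]
Part (i) follows from Proposition~\ref{prop:local}(a), since anisotropic simple groups over $p$-adic fields have type $A$.

The local assertions of (ii) are contained in Proposition~\ref{prop:local}(b). By a theorem of Harder \cite[Satz~4.3.3]{Harder}, the variety of parabolic subgroups of a given type has a $K$-point if it has a point over every completion. A Galois orbit of vertices is therefore distinguished over $K$ exactly when it lies in $I_v$ for every $v$. So the indices over $K$ agree as well.

Under \eqref{eq:kernel}, the classes $\xi_1$ and $\xi_2$ agree at every place. For an adjoint semisimple group over a number field, the map
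\[
H^1(K,G^*)\longrightarrow\prod_vH^1(K_v,G^*)
\]
is injective \cite[Theorem~6.22]{PlR}. Hence $\xi_1=\xi_2$ and $G_1\simeq G_2$.

In the tables of~\cite{Tits}, an anisotropic kernel over a $p$-adic field has a component other than $A_1$ only for inner forms of the types $A_n$ $(n\ge2)$, $D_{2n+1}$ and $E_6$. For the groups of forms, recall that the anisotropic part of a quadratic form over a $p$-adic field has dimension at most four. That of a Hermitian form has dimension at most two. If the quadratic extension splits at $v$, the unitary group is split there. In each case \eqref{eq:kernel} holds.
\end{proof}

For Hermitian forms of dimension at least three, an isomorphism of projective unitary groups means that the quadratic extensions coincide and the forms are similar. This gives the statement about $\SU(H)$ in the introduction.

\subsection{Thin groups and hyperbolic manifolds}

\begin{corollary}\label{cor:envelope}
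In Theorem~\ref{thm:number}, the two groups are unbounded at the same finite places. Let $S$ consist of these and the archimedean places. In case \textup{(iii)}, after identifying the hulls, both groups have finite-index subgroups in $G_1(\mathcal O_{K,S})$, and $S$ is the smallest set containing the archimedean places with this property.
\end{corollary}
\begin{proof}
Let $v$ be finite. A bounded group has $\theta_v=\varnothing$. Conversely, if $\theta_v(\Gamma_i)=\varnothing$, then all adjoint traces are integral at $v$. Since $\Ad\Gamma_i$ spans the matrix algebra, nondegeneracy of the trace pairing shows that $\Gamma_i$ is bounded. The first assertion now follows from \eqref{eq:match}. A finitely generated group is integral at almost all places, and it is virtually integral at a finite place exactly when it is bounded there. This gives the second assertion.
\end{proof}

\begin{corollary}\label{cor:manifolds}
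Let $\mathcal M_1,\mathcal M_2$ be length-commensurable manifolds of finite volume. Suppose that both are orientable real hyperbolic of dimension $n\ge4$, or that both are complex hyperbolic of complex dimension $n\ge2$. Their fundamental groups have the same trace field, and their hulls have isomorphic Tits indices over it and over all its completions. The hulls are isomorphic in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the manifolds are real hyperbolic and $n\not\equiv1\pmod4$;
\item the hull of $\mathcal M_1$ is the projective group of a quadratic or Hermitian form, as in Theorem~\ref{thm:number}\textup{(iii)};
\item $\mathcal M_1$ is noncompact.
\end{enumerate}
\end{corollary}
\begin{proof}
The fundamental groups are lattices in the real points of a simple group. They are finitely generated and Zariski-dense, and their trace fields are number fields by local rigidity \cite[7.67--7.68]{Rag}. Their semisimple elements of infinite order are the loxodromic ones. If $\gamma$ has translation length $\ell$, the product of the eigenvalues of $\Ad\gamma$ outside the unit circle is $\pm e^{c\ell}$, where $c>0$ depends only on the symmetric space. So length-commensurability implies weak commensurability, and Theorem~\ref{thm:number} applies.

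In case (a), the type is $B_{n/2}$, or $D_{(n+1)/2}$ with $(n+1)/2$ even. Case (b) is part of the theorem. In case (c), the lattice contains a nontrivial unipotent element, so its hull has a proper parabolic $K$-subgroup. Over $\R$ this is the stabilizer of an isotropic line. By~\cite{Tits}, a $K$-form with such a parabolic subgroup is as in (b).
\end{proof}

\section{Rigidity over a rational function field}
\label{sec:rational}

\begin{theorem}\label{thm:rational}
Let $\Gamma_1,\Gamma_2$ be finitely generated, Zariski-dense, weakly commensurable subgroups with trace field $K=k(z)$, where $k$ is a number field. Suppose that their hulls are both of type $B_n$, or both of type $G_2$, or both projective unitary groups of Hermitian forms of odd dimension $m\ge3$ over quadratic extensions of $K$. Then the hulls are isomorphic over $K$.
\end{theorem}

We encode each hull by a quadratic form and compare the residues of the two forms. The locally compact places determine these residues up to one local ambiguity, which the other admissible places remove. The facts on quadratic and Hermitian forms used below can be found in \cite[Chapters~5, 6 and~10]{Sch}. We write $\dim_{\rm an}$ for the dimension of the anisotropic part, and $W(F)$ for the Witt ring of a field $F$.

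\subsection{Quadratic forms over an irrational circle}

Let $F$ be a $p$-adic field, and let $r>0$ have no positive power in $|F^\times|$. Let $\mathcal H_r$ be the set of series $\sum_{n\in\Z}y_ns^n$ over $F$ with $|y_n|r^n\to0$ as $|n|\to\infty$. With the absolute value $\max_n|y_n|r^n$, it is a complete field with the same finite residue field as $F$.

\begin{lemma}\label{lem:springer}
Let $a,b$ be quadratic forms over $F$, and let $N$ be the norm form of the quaternion division algebra over $F$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Over $\mathcal H_r$, we have $\dim_{\rm an}(a\perp sb)=\dim_{\rm an}a+\dim_{\rm an}b$.
\item Over $F$, we have $\dim_{\rm an}(a\perp N)=4-\dim_{\rm an}a$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $a$ and $b$ are anisotropic. For (i), the polar form of $a$ satisfies $|a(x,y)|^2\le|a(x)|\,|a(y)|$ over $F$. Otherwise $x$ and $y$ would be independent, and Hensel's lemma would give a zero of $\lambda\mapsto a(x+\lambda y)$. Let $y=\sum y_ns^n$ be a nonzero vector over $\mathcal H_r$. The numbers $|a(y_n)|r^{2n}$ with $y_n\ne0$ are pairwise distinct. By the inequality, the largest of them strictly dominates all other terms in the expansion of $a(y)$. Hence $|a(y)|\in|F^\times|r^{2\Z}$. In the same way, $sb$ takes nonzero vectors to values of absolute value in $|F^\times|r^{2\Z+1}$. These sets are disjoint, so $a\perp sb$ is anisotropic.

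For (ii), recall that $N$ is the only anisotropic form of dimension four over $F$, and that $F$ has none of larger dimension. If $\dim a\le3$, the form $N\perp-a$ has dimension $4+\dim a$, hence Witt index at least $\dim a/2$. More precisely, $a$ is a subform of $N$. This holds in dimension one because $N$ is universal. It holds in dimension two because every quadratic extension of $F$ embeds in the quaternion algebra and $N$ is isometric to its scalar multiples. In dimension three, $a\perp\langle\det a\rangle$ is anisotropic, hence is $N$. Thus in all cases $N\simeq a\perp a'$. Since $N\simeq-N$, the Witt class of $a\perp N$ is that of the anisotropic form $-a'$.
\end{proof}

\subsection{Comparison of residues}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
\emph{The quadratic forms.}
In type $B_n$, let $Q_i$ be the quadratic form of dimension $2n+1$ and determinant one whose special orthogonal group is $G_i$. In type $G_2$, let $Q_i$ be the norm form of the octonion algebra of $G_i$. In the unitary case, the quadratic extension is cut out by the Galois action on the Dynkin diagram, so it is the same for both hulls by Theorem~\ref{thm:indices}. Scale the Hermitian forms $H_i$ to have determinant one modulo norms, which is possible because $m$ is odd, and put $Q_i(x)=H_i(x,x)$. In each case, the isometry class of $Q_i$ determines $G_i$. These forms have three further properties.
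\begin{enumerate}[label=\textup{(\arabic*)}]
\item At every admissible place, $Q_1$ and $Q_2$ have the same Witt index. In each of the three cases, this index is determined by $|I_v(G_i)|$ and by the splitting behavior of the quadratic extension, so Theorem~\ref{thm:indices} applies.
\item Over no extension of $K$ is $\dim_{\rm an}Q_i$ equal to four. It is odd in type $B_n$, equal to $0$ or $8$ in type $G_2$, and either zero or twice an odd number in the unitary case.
\item Over every locally compact completion, $Q_1\simeq Q_2$. Over a local field, an octonion algebra is determined by whether it splits. An odd-dimensional quadratic or Hermitian form of determinant one is determined by its dimension and Witt index. So this follows from (1).
\end{enumerate}

\emph{Specialization near a closed point.}
Let $z_0$ be algebraic over $k$, and put $k_0=k(z_0)$ and $s=z-z_0$. Diagonalize $Q_1$ and $Q_2$ over $K$. Each diagonal entry has the form $cs^eu(s)$, with $c\in k_0^\times$, $e\in\Z$, $u\in k_0(s)$ and $u(0)=1$. Over any extension of $k_0(s)$ in which these finitely many functions $u$ are squares, we obtain
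\begin{equation}\label{eq:residue}
Q_i\simeq a_i\perp sb_i,
\end{equation}
for fixed forms $a_i,b_i$ over $k_0$. Up to a common scalar, $b_i$ is the second residue of $Q_i$ at the closed point defined by $z_0$. Let $a$ and $b$ be the Witt classes of $a_1\perp-a_2$ and $b_1\perp-b_2$. We claim that $a=b=0$.

Let $F$ be a real or $p$-adic completion of $k_0$. Every square class of $F$ contains arbitrarily small transcendental elements $\epsilon$. The substitution $s=\epsilon$ embeds $K$ in $F$, with locally compact closure, and makes the functions $u$ squares. By (3) and \eqref{eq:residue},
\[
a+\langle\epsilon\rangle b=0\quad\text{in }W(F)\qquad\text{for all }\epsilon\in F^\times.
\]
Thus $a=-b$ and $\langle1,-\epsilon\rangle b=0$ for all $\epsilon$. If $F$ is real, the choice $\epsilon=-1$ gives $a=b=0$ in $W(F)$. If $F$ is $p$-adic, the discriminant of $\langle1,-\epsilon\rangle b$ shows that $b$ has even dimension. Its Clifford invariant then shows that the signed discriminant of $b$ pairs trivially with every $\epsilon$, and so is a square. Hence $a=b$ in $W(F)$, and this class is either zero or the class of $N$.

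\emph{Exclusion of the quaternion class.}
Suppose that $a=b=N$ in $W(F)$. Choose $r$ as above, so small that the functions $u$ are squares in $\mathcal H_r$. Also take it so small that Newton's iteration for the minimal polynomial of $z_0$ over $k$, started at $z=z_0+s$, converges to $z_0$. The closure of $K$ in $\mathcal H_r$ then contains $z_0$, hence $F$ and $s$. Therefore $\mathcal H_r=K_v$ for an admissible place $v$. By \eqref{eq:residue} and Lemma~\ref{lem:springer}, over this field
\[
\dim_{\rm an}Q_1=(4-\dim_{\rm an}a_2)+(4-\dim_{\rm an}b_2)=8-\dim_{\rm an}Q_2.
\]
By (1), both anisotropic dimensions equal four. This contradicts (2).

\emph{The global isometry.}
The classes $a$ and $b$ vanish over every real and $p$-adic completion of $k_0$. By the Hasse--Minkowski theorem, they vanish in $W(k_0)$. So the class of $Q_1\perp-Q_2$ has zero second residue at every closed point of the affine line. Milnor's exact sequence
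\[
0\longrightarrow W(k)\longrightarrow W(k(z))\longrightarrow\bigoplus_xW(k(x))
\]
shows that it comes from $W(k)$. For $z_0=0$, that constant class is $a$, which is zero. The forms $Q_1$ and $Q_2$ have the same dimension, so they are isometric, and $G_1\simeq G_2$.
\end{proof}

\end{document}
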